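\documentclass[11pt]{article}

\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbf P}
\newcommand{\AF}{\mathbf A}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\ara}{\operatorname{ara}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}

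\title{Defining Smooth Subvarieties of $\PP^n$ by $n-1$ Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1973 Eisenbud and Evans proved that every nonempty algebraic set in $\PP^n$ is an
intersection of $n$ hypersurfaces. Whether $n-1$ suffice for connected sets of positive
dimension is a long-standing problem; for curves it is the set-theoretic complete
intersection problem. In characteristic zero we give a positive answer for every smooth
connected variety of codimension at least three that contains a line. For an arbitrary
smooth connected variety $X$ with $1\le\dim X\le n-3$, we find $n-1$ hypersurfaces whose
intersection is the union of $X$ and a single line. In particular, for $n\ge4$ every smooth
connected curve in $\PP^n$ becomes a set-theoretic complete intersection once one line is
attached to it. All equations are homogeneous, and the embedding is not changed. As an
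application, smooth irrational scrolls of codimension at least three, including the Segre
products $C\times\PP^r$ with $g(C)\ge1$ and $r\ge1$, have arithmetic rank exactly $n-1$.
The problem for irreducible curves is not settled here.
\end{abstract}

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. A \emph{form} is a
homogeneous polynomial of positive degree, possibly zero, and $V(f_1,\ldots,f_r)$ denotes
the common zero set of forms in projective space.

The \emph{arithmetic rank} of a closed subset $X\subset\PP^n$ is
\[
 \ara(X)=\min\{r: X=V(f_1,\ldots,f_r)\text{ for some forms }f_1,\ldots,f_r\}.
\]
Kronecker showed that $\ara(X)\le n+1$ \cite{Kronecker}. Eisenbud and Evans lowered the
bound to $n$ for nonempty $X$ \cite{EisenbudEvans}; the affine statement is also due to
Storch \cite{Storch}. An intersection of $n-1$ hypersurfaces is connected and has positive
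dimension, so the next step is the following question.
\begin{equation}\label{eq:problem}
 \text{If $X\subset\PP^n$ is connected and $\dim X\ge1$, is $\ara(X)\le n-1$?}
\end{equation}
For curves, \eqref{eq:problem} asks whether every connected curve is a set-theoretic
complete intersection; see \cite[Chapter~III]{HartshorneAmple} and the survey
\cite{LyubeznikSurvey}. Coherent cohomology gives no obstruction, because the complement of
such an $X$ has cohomological dimension at most $n-2$ \cite{HartshorneCD}.

The affine analogue is known for local complete intersections. It is due to Ferrand and
Szpiro for space curves \cite{Ferrand,Szpiro}, to Mohan Kumar for curves in $\AF^n$
\cite{MohanKumar}, and to Lyubeznik in higher dimension \cite{LyubeznikAffine}. Applied to a
smooth projective variety, these theorems give $n-1$ equations that are correct away from a
hyperplane. They leave an uncontrolled residual set inside that hyperplane.

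Our first result answers \eqref{eq:problem} for smooth varieties of codimension at least
three that contain a line.

\begin{theorem}[Varieties containing a line]\label{thm:intro-line}
Let $X\subset\PP^n$ be a smooth connected projective variety with $\dim X\le n-3$. If $X$
contains a line, then
\[
        \ara(X)\le n-1 .
\]
\end{theorem}

One line is enough, and it need not move in $X$. In particular the hypothesis places no
restriction on the birational type in dimension at least two, since the blow-up of a point
can be embedded so that its exceptional divisor is a linear space.

When $X$ contains no line, the residual set can still be reduced to one.

\begin{theorem}[One residual line]\label{thm:intro-residual}
Let $X\subset\PP^n$ be a smooth connected projective variety with $1\le\dim X\le n-3$. There
are a line $\ell\subset\PP^n$ and forms $f_1,\ldots,f_{n-1}$ such that
\[
        V(f_1,\ldots,f_{n-1})=X\cup\ell .
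\]
If $X$ is a curve not contained in a plane, then $\ell$ can be taken to be a general line
through a general point of $X$.
\end{theorem}

An intersection of $n-1$ hypersurfaces has no isolated points. A line is therefore the
smallest possible nonempty residual, in both dimension and degree. We do not know how to
remove it when $X$ contains no line, so \eqref{eq:problem} is not answered here for
irreducible curves.

For irregular varieties the bound of Theorem~\ref{thm:intro-line} meets the known lower
bound from \'etale cohomology.

\begin{corollary}[Exact arithmetic rank]\label{cor:intro-exact}
Let $X$ be as in Theorem~\ref{thm:intro-line}, and suppose that
$H^1_{\mathrm{\acute et}}(X,\ZZ/l)\ne0$ for some prime $l$. Then $\ara(X)=n-1$. This applies
to every smooth scroll $X$ over a curve of positive genus with $2\le\dim X\le n-3$. In
particular it applies to the Segre product $C\times\PP^r$, for every smooth connected
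embedded curve $C$ of positive genus and every $r\ge1$.
\end{corollary}

The central case is a curve $C$ together with a line $\ell$ meeting it, and we treat it in
three steps. First we construct a scroll $\Sigma$ on which $C\cup\ell$ is cut out by one form.
Next we find $n-2$ forms whose zero set is $\Sigma\cup\Sigma'$, where
\begin{equation}\label{eq:intro-residual}
        \Sigma'\cap\Sigma=\ell
        \qquad\text{and}\qquad
        \Sigma'\cap V(y_0)=\ell
\end{equation}
for a linear form $y_0$. Finally we glue a power of the equation on $\Sigma$ to a power of
$y_0$ on $\Sigma'$.

The second step uses the doubling construction of Ferrand \cite{Ferrand}, which serves, as in
\cite{Szpiro,MohanKumar}, to adjust the determinant of a conormal bundle. Homogeneous
equations lead to a circularity. The required determinant depends on the degrees of the
equations, while the degrees needed to extend equations from a double structure depend on
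that structure. The new input is a way around this. We use only double structures that are
constant along the rulings of $\Sigma$, and we show that the equations we need for all of them
lie in one finitely generated module over the ring of the projection from $\ell$. This gives
an extension bound that is independent of the double structure. It also lets us prescribe
the equations on a whole hyperplane, which yields the second condition in
\eqref{eq:intro-residual}.

Section~\ref{sec:criterion} contains the gluing criterion. Section~\ref{sec:scroll}
constructs the scroll, and Section~\ref{sec:extension} proves the uniform extension bound.
The case of curves is completed in Section~\ref{sec:curves}. Section~\ref{sec:higher} passes
to higher dimension and proves Theorems~\ref{thm:intro-line} and~\ref{thm:intro-residual}.
Section~\ref{sec:scope} proves Corollary~\ref{cor:intro-exact} and compares the results with
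earlier work.

\section{A criterion for the last equation}\label{sec:criterion}

We write $I(Y)$ for the homogeneous ideal of a closed set $Y$. The following gluing
statement is a standard consequence of the Nullstellensatz.

\begin{lemma}\label{lem:glue}
Let $Y,Y'\subset\PP^n$ be closed sets, and let $G,G'$ be forms vanishing on $Y\cap Y'$. There
is a form that restricts to a positive power of $G$ on $Y$ and to a positive power of $G'$ on
$Y'$.
\end{lemma}

\begin{proof}
After replacing $G$ and $G'$ by powers, they have the same degree and lie in $I(Y)+I(Y')$.
Write $G-G'=\alpha-\alpha'$ with $\alpha\in I(Y)$ and $\alpha'\in I(Y')$ homogeneous of that
degree. Then $G-\alpha=G'-\alpha'$ is the required form.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $Z,\Sigma\subset\PP^n$ be closed sets. Let $f_1,\ldots,f_m,y$ be forms vanishing on $Z$,
and let $\gamma$ be a form vanishing on $Z\cap\Sigma$. Assume that
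\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sigma\setminus Z$ is an open subset of $V(f_1,\ldots,f_m)$;
\item $V(f_1,\ldots,f_m,y)\subset Z\cup\Sigma$.
\end{enumerate}
Then there is a form $f_{m+1}$ such that
\[
        V(f_1,\ldots,f_{m+1})=Z\cup\bigl(\Sigma\cap V(\gamma)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\Sigma'$ be the complement of $\Sigma\setminus Z$ in $V(f_1,\ldots,f_m)$. It is closed by
(i) and contains $Z$. Moreover
\[
 V(f_1,\ldots,f_m)=\Sigma\cup\Sigma',\qquad
 \Sigma\cap\Sigma'=\Sigma\cap Z,\qquad
 \Sigma'\cap V(y)=Z,
\]
the last equality by (ii). Both $\gamma$ and $y$ vanish on $\Sigma\cap\Sigma'$. By
Lemma~\ref{lem:glue} we can take for $f_{m+1}$ a form that restricts to a power of $\gamma$ on
$\Sigma$ and to a power of $y$ on $\Sigma'$.
\end{proof}

\section{A scroll through a curve and a line}\label{sec:scroll}

In Sections~\ref{sec:scroll}--\ref{sec:curves} we assume $n\ge4$ and put $m=n-2$. Fix a line
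$\ell$ and coordinates $s,t,y_0,\ldots,y_m$ with $\ell=V(y_0,\ldots,y_m)$. Set
\[
        A=k[y_0,\ldots,y_m],\qquad U=\PP^n\setminus\ell,
\]
and let $\pi:U\to\PP^m$ be the projection from $\ell$. Its fibers are affine planes.

Let $C\ne\ell$ be a smooth connected curve in $\PP^n$. The scheme $E=C\cap\ell$ is an
effective divisor on $C$. Put
\[
        H=\OO_C(1),\qquad B=H(-E),\qquad C^\circ=C\setminus\ell .
\]
We identify $B$ with $H$ on $C^\circ$. The $y_i$ generate $B$ and define a morphism
$\bar\pi:C\to\PP^m$ extending $\pi|_{C^\circ}$. Our standing hypothesis is
\begin{equation}\label{eq:hypothesis}
        E\ne0,\qquad\text{and $\bar\pi$ is birational onto its image.}
\end{equation}
Thus $C^\circ$ is affine and $d=\deg B$ is positive. Let $Q$ be the finite set of points
$r\in C^\circ$ such that either $d\bar\pi$ vanishes at $r$, or $\pi(r)=\pi(r')$ for some other
point $r'\in C^\circ$.

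\subsection{Construction of the scroll}

\begin{proposition}\label{prop:scroll}
There is an irreducible projective surface $\Sigma\supset C\cup\ell$ with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The surface $\Sigma^\circ=\Sigma\setminus\ell$ is the total space of a line bundle
      $p:\Sigma^\circ\to C^\circ$. The fibers of $p$ are affine lines in the fibers of $\pi$,
      and $\pi|_{\Sigma^\circ}=\bar\pi\circ p$.
\item There is a form $\gamma$ with $\Sigma\cap V(\gamma)=C\cup\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a point $\lambda\in\ell\setminus C$ that lies on no chord joining two points of $Q$ and
on no tangent line to $C$ at a point of $Q$. This excludes only finitely many points of
$\ell$. After a linear change of $s,t$ we have $\lambda=[1:0:\cdots:0]$.

For $\kappa\gg0$ the line bundle
\[
        M=\OO_C(\kappa E)\otimes H^{-1}
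\]
is ample and globally generated, and it has a nonzero section $\psi_1$ vanishing on the
divisor $2Q+E$. Choose $\psi_0\in H^0(M)$ having no zero in common with $\psi_1$. Let
$p:\widetilde\Sigma=\PP(H\oplus M)\to C$ be the ruled surface with $p_*\OO(1)=H\oplus M$, and
let
\[
 u\in H^0(\OO(1)\otimes p^*H^{-1}),\qquad v\in H^0(\OO(1)\otimes p^*M^{-1})
\]
be its fiber coordinates. Consider
\[
        \nu=[\,us+v\psi_0:ut+v\psi_1:uy_0:\cdots:uy_m\,].
\]
At a common zero of these sections we would have $u=0$. Over $C^\circ$ this is because some
$y_i$ is nonzero, and over $E$ it is because $\psi_1=0$ and $t\ne0$. But then $v\ne0$ and
$\psi_0=\psi_1=0$, which is impossible. Hence $\nu$ is a morphism to $\PP^n$, and it is finite
because $\OO(1)$ is ample. Let $\Sigma$ be its image. The section $v=0$ maps onto $C$, each
fiber over $E$ maps onto $\ell$, and set-theoretically
\[
        \nu^{-1}(\ell)=\{u=0\}\cup p^{-1}(E).
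\]
So $\nu^{-1}(U)$ is the total space of a line bundle over $C^\circ$, and
$\pi\circ\nu=\bar\pi\circ p$ there.

To prove (i), it remains to show that the finite map $\nu^{-1}(U)\to U$ is injective and
unramified, hence a closed immersion. It embeds each fiber of $p$ as an affine line. The
images of the fibers over $r\ne r'$ can meet only if $\pi(r)=\pi(r')$. In that case
$r,r'\in Q$, and the images lie on the lines joining $\lambda$ to $r$ and to $r'$. These lines
are distinct by the choice of $\lambda$, so they do not meet in $U$. Over $r\notin Q$ the
differential of $\nu$ is injective because $d\bar\pi\ne0$. At $r\in Q$ the function
$\psi_1/\psi_0$ vanishes to order at least two. Thus, to first order along the fiber, $\nu$
parametrizes the cone over $C$ with vertex $\lambda$. Its differential is injective because
$\lambda$ is not on the tangent line at $r$.

For (ii), let $\varepsilon$ be a section of $H\otimes M=\OO_C(\kappa E)$ with divisor
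$\kappa E$. The section $uv\varepsilon$ of $\nu^*\OO(2)$ has zero set $\nu^{-1}(C\cup\ell)$. By
(i), the conductor of $\OO_\Sigma\subset\nu_*\OO_{\widetilde\Sigma}$ defines a subscheme of
$\widetilde\Sigma$ supported in $\nu^{-1}(\ell)$. A power of $uv\varepsilon$ lies in the
conductor, and so it descends to $\Sigma$. A further power is the restriction of a form
$\gamma$.
\end{proof}

In particular $\Sigma^\circ$ is a smooth affine surface. Since $\OO_U(1)=\pi^*\OO(1)$, there
is an isomorphism
\begin{equation}\label{eq:twist}
        p^*H\simeq\OO_{\Sigma^\circ}(1),\qquad p^*y_i\longmapsto y_i .
\end{equation}

\subsection{A hyperplane section and the conormal bundle}

Make a general linear change of $y_0,\ldots,y_m$. By \eqref{eq:hypothesis}, the divisor of
$y_0\in H^0(B)$ is then a reduced divisor
\[
        R=r_1+\cdots+r_d
\]
contained in $C^\circ\setminus Q$. The points $q_j=\pi(r_j)$ are distinct, and
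$y_1(q_j)\ne0$. Let $\Lambda\subset U$ be the hyperplane $y_0=0$. As schemes,
\[
        \Sigma^\circ\cap\Lambda=D_1\sqcup\cdots\sqcup D_d,\qquad D_j=p^{-1}(r_j).
\]
On the chart $y_1\ne0$ of $\Lambda$ put
\[
        z_{j,i}=\frac{y_{i+1}}{y_1}-\frac{y_{i+1}}{y_1}(q_j)\qquad(1\le i\le m-1),
\]
and write $z_j$ for this list of functions. The affine line $D_j$ has ideal $(z_j,w_j)$, where
$w_j$ is a polynomial of degree one in $s/y_1$ and $t/y_1$.

Let $\cI\subset\OO_U$ be the ideal of $\Sigma^\circ$, and let $\cN=\cI/\cI^2$ be its conormal
bundle, of rank $m$. Since $\Lambda$ meets $\Sigma^\circ$ transversally, $\cN|_{D_j}$ is the
conormal bundle of $D_j$ in $\Lambda$. It has the basis $z_j,w_j$.

\begin{lemma}\label{lem:conormal}
There are a vector bundle $\cV$ on $C$ and an isomorphism $p^*(\cV|_{C^\circ})\simeq\cN$ that
identifies each fiber $\cV_{r_j}$ with the $k$-linear span of $z_j,w_j$.
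\end{lemma}

\begin{proof}
The kernel $\cK$ of $\bar\pi^*\Omega_{\PP^m}\to\Omega_C$, restricted to $C^\circ$, is a
subbundle of rank $m-1$. Since $\pi$ is smooth, $p^*\cK$ is a subbundle of
$\Omega_U|_{\Sigma^\circ}$. It maps to zero in $\Omega_{\Sigma^\circ}$, so it is a subbundle of
$\cN$. The curve $\bar\pi(C)$ is transversal to $y_0=0$ at $q_j$, and therefore $\cK_{r_j}$ is
the span of $z_j$.

As $\Pic\Sigma^\circ=\Pic C^\circ$, the line bundle $\cN/p^*\cK$ has the form $p^*\cL$. The
image of $w_j$ generates its restriction to $D_j\simeq\AF^1$, so this image is a nonzero
element of $\cL_{r_j}$. Sending it back to $w_j$ splits $\cN\to p^*\cL$ over $D_j$. Since
$\Sigma^\circ$ is affine, these splittings extend to a splitting over $\Sigma^\circ$. Take for
$\cV$ any vector bundle on $C$ extending $\cK\oplus\cL$.
\end{proof}

\subsection{The second infinitesimal neighborhood}

Let $W\subset U$ be the closed subscheme defined by $\cI^3$. It is affine. Its intersection
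with $\Lambda$ is the disjoint union of the subschemes $W_j\subset\Lambda$ defined by
$(z_j,w_j)^3$.

\begin{lemma}[Linearization]\label{lem:linearization}
There exist
\begin{enumerate}[label=\textup{(\roman*)}]
\item a morphism $\rho:W\to C^\circ$ that extends $p$ and factors through the point $r_j$ on
      $W_j$;
\item an isomorphism $\rho^*H\simeq\OO_W(1)$ that extends \eqref{eq:twist} and sends
      $\rho^*y_1$ to $y_1$ on each $W_j$;
\item an $\OO_W$-linear map $\iota:\rho^*\cV\to\cI/\cI^3$ that lifts the isomorphism of
      Lemma~\ref{lem:conormal} and, on $W_j$, sends the basis $z_j,w_j$ of $\cV_{r_j}$ to the
      functions $z_j,w_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0\subset W$ be the scheme-theoretic union of $\Sigma^\circ$ and the $W_j$. A function on
$W_0$ is a collection of functions on these pieces that agree on the $D_j$. The conditions in
(i) therefore define a morphism $W_0\to C^\circ$. It extends to $W$ because $C^\circ$ is
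smooth, $W$ is affine, and the ideal of $W_0$ in $W$ is nilpotent. Likewise, the conditions in
(ii) define a generator of $\OO_W(1)\otimes\rho^*H^{-1}$ over $W_0$, and any lift of it to $W$
is a generator.

Since $y_0$ is a nonzerodivisor on $\Sigma^\circ$, the module $(\cI/\cI^3)\otimes\OO_\Lambda$
is the direct sum of the modules $(z_j,w_j)/(z_j,w_j)^3$. The conditions in (iii) thus define
a map from $\rho^*\cV$ to the fiber product of $\cN$ and $(\cI/\cI^3)\otimes\OO_\Lambda$ over
$\cN\otimes\OO_\Lambda$. This fiber product is a quotient of $\cI/\cI^3$. The map lifts because
$\rho^*\cV$ is a projective module on the affine scheme $W$.
\end{proof}

\section{Uniform extension from finite generation}\label{sec:extension}

Fix the data of Lemma~\ref{lem:linearization}. For $a\ge0$ set
\[
        \Theta_a=H^0\bigl(C,(\cV\oplus\Sym^2\cV)\otimes B^a\bigr).
\]
Multiplication in $\OO_W$ extends $\iota$ to $\rho^*\Sym^2\cV$. We obtain linear maps
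\[
        \iota:\Theta_a\longrightarrow H^0\bigl(W,(\cI/\cI^3)(a)\bigr)\subset H^0(W,\OO_W(a)).
\]
Trivialize $B$ at $r_j$ by $y_1$. The value $\theta(r_j)$ of an element $\theta\in\Theta_a$ is
then a polynomial of degree at most two in $z_j,w_j$, without constant term, and
\begin{equation}\label{eq:value}
        \iota(\theta)|_{W_j}=y_1^a\,\theta(r_j).
\end{equation}

\begin{proposition}[Uniform extension]\label{prop:extension}
There is an integer $a_0\ge1$ with the following property. Let $a\ge a_0$, let
$\theta\in\Theta_a$, and let $\varphi$ be a form of degree $a$ whose degree in the variables
$s,t$ is at most two. Suppose that $\varphi|_{W_j}=y_1^a\theta(r_j)$ for all $j$. Then there is
a form $f$ of degree $a$ with
\[
        f|_W=\iota(\theta),\qquad f|_\Lambda=\varphi|_\Lambda .
\]
\end{proposition}

\begin{proof}
For a closed subscheme $T\subset U$, consider the graded $A$-module
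$\Gamma_*(T)=\bigoplus_{a\ge0}H^0(T,\OO_T(a))$.

The $A$-module $\Theta=\bigoplus_{a\ge0}\Theta_a$ is finitely generated, since it consists of
the sections of the nonnegative twists of the coherent sheaf
$\bar\pi_*(\cV\oplus\Sym^2\cV)$. Let $\tau_1,\ldots,\tau_c$ be homogeneous generators. The map
$\iota:\Theta\to\Gamma_*(W)$ need not be $A$-linear, but it satisfies
\[
        \iota(y_i\theta)=(y_i+\delta_i)\,\iota(\theta),
        \qquad \delta_i=\rho^*y_i-y_i\in H^0(W,\OO_W(1)).
\]
By \eqref{eq:twist} each $\delta_i$ vanishes on $\Sigma^\circ$, so any product of three of them
is zero. Hence $\iota(\Theta)$ is contained in the $A$-module $\cM$ generated by the finitely
many elements
\[
        \iota(\tau_\alpha),\qquad \delta_i\,\iota(\tau_\alpha),\qquad
        \delta_i\delta_{i'}\,\iota(\tau_\alpha).
\]
Let $\cM'\subset\Gamma_*(\Lambda)$ be the $A$-module generated by $1,s,t,s^2,st,t^2$. The pairs
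in $\cM\oplus\cM'$ that agree on $W\cap\Lambda$ form a graded $A$-submodule
\[
        \cM''\subset\Gamma_*(W\cup\Lambda),
\]
where the union is scheme-theoretic. It is finitely generated because $A$ is Noetherian. By
\eqref{eq:value}, it contains every pair $(\iota(\theta),\varphi|_\Lambda)$ that satisfies the
compatibility condition of the statement.

Let $\sigma\in\cM''$ be homogeneous. The part of $W\cup\Lambda$ where $y_i\ne0$ is closed in
the affine space $\{y_i\ne0\}$. So there are an integer $N$ and a form $F$ such that
$y_i^N\sigma-F$ vanishes on this part. This difference is then killed by a power of $y_i$.
Thus, for every $i$, some power of $y_i$ times $\sigma$ is the restriction of a form. The
quotient of $\cM''$ by its submodule of restrictions of polynomials is therefore finitely
generated and killed by a power of $(y_0,\ldots,y_m)$. It vanishes in all large degrees.
\end{proof}

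\section{Curves with one line attached}\label{sec:curves}

We now choose the data to which Proposition~\ref{prop:extension} will be applied.

\subsection{Equations along the scroll}

The next lemma is a form of Ferrand's construction \cite{Ferrand} with uniform bounds. The
doubling line bundle $L$ depends on the degrees $a$ and $b$, but its degree does not.

\begin{lemma}\label{lem:frame}
There are positive integers $a_1$ and $c_1$ with the following property. For all $a\ge a_1$ and
$b\ge a+c_1$ there are an exact sequence of vector bundles
\[
        0\longrightarrow\cE\longrightarrow\cV\longrightarrow L\longrightarrow0
\]
with $L$ of rank one, and elements $\theta_1,\ldots,\theta_{m-1}\in\Theta_a$ and
$\theta_m\in\Theta_b$ with values in $\cE\oplus\Sym^2\cV$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\theta_i(r_j)=z_{j,i}$ for $i\le m-1$ and all $j$;
\item at every point of $C^\circ$, after trivializing $B$, the images of
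      $\theta_1,\ldots,\theta_m$ form a basis of the fiber of $\cE\oplus L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be the genus of $C$. Call a vector bundle $\cA$ on $C$ \emph{large} if all its nonzero
quotient bundles have slope greater than $2g-1+d$. By Serre duality, a large bundle satisfies
$H^1(\cA)=0$ and $H^1(\cA(-R-r))=0$ for every $r\in C$. For $r\notin R$, the values of a
section of $\cA$ at $r_1,\ldots,r_d,r$ can therefore be prescribed arbitrarily.

Fix $d_0$ such that $\cV^\vee\otimes L$ is large for every line bundle $L$ of degree $d_0$. For
such an $L$, prescribe at each $r_j$ a nonzero map $\cV_{r_j}\to L_{r_j}$ that kills $z_j$. In
the affine space of maps $\cV\to L$ with these values, vanishing at a given point $r\notin R$
is a condition of codimension $m\ge2$. A general member is thus surjective. Put
\[
        \cE=\ker(\cV\to L),\qquad \cE'=\ker(\Sym^2\cV\to L^2).
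\]
The fiber $\cE_{r_j}$ is spanned by $z_j$.

The degrees of $\cE$ and $\cE'$ depend only on $d_0$. Their subsheaves have degrees bounded
above, being subsheaves of the fixed bundles $\cV$ and $\Sym^2\cV$. Consequently the slopes of
their quotients are bounded below, independently of $L$ and of the surjection. We can
therefore fix $a_1$ such that
\[
        \cE\otimes B^a,\qquad \cE'\otimes B^a,\qquad \Sym^2\cV\otimes B^a
\]
are large for all $a\ge a_1$ and all these choices. We also require
$\deg\cV+d_0+a_1d\ge0$. Fix $c_1\ge1$ with $c_1d>2g-2$.

Now let $a\ge a_1$ and $b\ge a+c_1$. Choose a point $e$ of $E$ and set
\[
 N=\deg\cV+d_0+\bigl((m-1)a+b\bigr)d,\qquad
 L=\OO_C(Ne)\otimes(\det\cV)^{-1}\otimes B^{-(m-1)a-b}.
\]
Then $N\ge0$ and $\deg L=d_0$. Choose a surjection $\cV\to L$ as above. The bundle
$\cF=\cE\oplus L^2$ has rank $m$ and determinant $\det\cV\otimes L$. It is the quotient of
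$\cE\oplus\Sym^2\cV$ by $\cE'$.

Choose general sections $\theta_1,\ldots,\theta_{m-1}$ of $(\cE\oplus\Sym^2\cV)\otimes B^a$
subject to (i). Their images in $\cF\otimes B^a$ are independent at the points of $R$. At any
other point, dependence is a condition of codimension two. They are therefore independent
everywhere. Computing determinants, we obtain an exact sequence
\[
 0\longrightarrow(B^{b-a})^{\oplus(m-1)}\longrightarrow\cF\otimes B^b
  \longrightarrow\OO_C(Ne)\longrightarrow0 .
\]
The section of $\OO_C(Ne)$ with divisor $Ne$ has no zero on $C^\circ$. It lifts to
$\cF\otimes B^b$ because $H^1(B^{b-a})=0$. It lifts further to a section $\theta_m$ of
$(\cE\oplus\Sym^2\cV)\otimes B^b$ because $H^1(\cE'\otimes B^b)=0$. This gives (ii).
\end{proof}

The linear part of $\theta_m(r_j)$ lies in the span of $z_j$. By (i) and (ii), its coefficient
of $w_j^2$ is nonzero. Hence
\begin{equation}\label{eq:last-value}
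        \theta_m(r_j)\equiv\beta_jw_j^2\pmod{(z_j)},\qquad \beta_j\in k^\times .
\end{equation}

\subsection{Equations on the hyperplane}

Regard the $q_j$ as points of $\PP^{m-1}=V(y_0)\subset\PP^m$.

\begin{lemma}\label{lem:hyperplane}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $a\gg0$ there are forms $\varphi_1,\ldots,\varphi_{m-1}\in k[y_1,\ldots,y_m]$ of
      degree $a$ whose common zero set $T\subset\PP^{m-1}$ is finite, and such that
      $\varphi_i/y_1^a\equiv z_{j,i}\pmod{(z_j)^3}$ for all $i,j$.
\item Fix such forms. For every $b\gg0$ the following holds. Given any polynomials $P_j$ of
      degree at most two in $z_j,w_j$, there is a form $\varphi_m\in k[s,t,y_1,\ldots,y_m]$ of
      degree $b$, of degree at most two in $s,t$, such that
      $\varphi_m/y_1^b\equiv P_j\pmod{(z_j)^3}$ for all $j$, and $\varphi_m$ has no zero on
      $\pi^{-1}(q)$ for $q\in T\setminus\{q_1,\ldots,q_d\}$.
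\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_0\subset\PP^{m-1}$ be the finite scheme supported at the $q_j$ and defined there by
$(z_j)^3$. For $a\gg0$, forms of degree $a$ can be prescribed arbitrarily on $T_0$, and the
ideal sheaf of $T_0$ is generated by forms of degree $a$. We can therefore choose the
$\varphi_i$ successively, with the required restrictions to $T_0$, so that $\varphi_i$ vanishes
identically on no positive-dimensional component of $V(\varphi_1,\ldots,\varphi_{i-1})$. This
proves (i).

For (ii), write $\varphi_m=\sum_{\alpha+\alpha'\le2}c_{\alpha\alpha'}s^\alpha t^{\alpha'}$,
where $c_{\alpha\alpha'}\in k[y_1,\ldots,y_m]$ has degree $b-\alpha-\alpha'$. For $b\gg0$ each
coefficient can be prescribed arbitrarily on the finite scheme $T_0\cup T$. On $T_0$ use the
coefficients of the $P_j$, expanded in $s/y_1$ and $t/y_1$. At the other points of $T$, take
$c_{00}$ nonzero and the remaining coefficients zero.
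\end{proof}

\subsection{The complete intersection}

\begin{theorem}[Curve and line]\label{thm:curve}
Let $n\ge4$, let $C\subset\PP^n$ be a smooth connected curve, and let $\ell\ne C$ be a line
meeting $C$. Suppose that projection from $\ell$ maps $C$ birationally onto its image. Then
$C\cup\ell$ is the zero set of $n-1$ forms.
\end{theorem}

\begin{proof}
Choose $a\ge\max(a_0,a_1)$ large enough for Lemma~\ref{lem:hyperplane}(i), and fix
$\varphi_1,\ldots,\varphi_{m-1}$. Then choose $b\ge a+c_1$ large enough for
Lemma~\ref{lem:hyperplane}(ii). Apply Lemma~\ref{lem:frame} to these $a$ and $b$, and finally
choose $\varphi_m$ with $P_j=\theta_m(r_j)$. Each pair $(\theta_i,\varphi_i)$ satisfies the
hypothesis of Proposition~\ref{prop:extension}. We obtain forms $f_1,\ldots,f_m$ with
\[
        f_i|_W=\iota(\theta_i),\qquad f_i|_\Lambda=\varphi_i|_\Lambda .
\]
They vanish on $\Sigma^\circ$, hence on its closure $\Sigma$, which contains $\ell$. We check the
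two conditions of Proposition~\ref{prop:criterion} for $Z=\ell$ and $y=y_0$.

Let $x\in\Sigma^\circ$. Near $p(x)$, trivialize $H$ and choose a basis of $\cV$ whose first
$m-1$ members are a basis of $\cE$. Apply $\iota$ to this basis and lift the results to elements
$\xi_1,\ldots,\xi_{m-1},\eta$ of $\OO_{U,x}$. They generate $I=\cI_x$. Put
\[
        J=(\xi_1,\ldots,\xi_{m-1},\eta^2).
\]
Then $\sqrt J=I$, and both $I^3$ and the ideals $\xi_iI$ are contained in $IJ$. Consequently
\[
        f_i\equiv\sum_{i'=1}^{m-1}\alpha_{ii'}\xi_{i'}+\alpha_{im}\eta^2\pmod{IJ}.
\]
Here the value of the matrix $(\alpha_{ii'})$ at $x$ expresses the images of the $\theta_i$ in
the fiber of $\cE\oplus L^2$ at $p(x)$. It is invertible by Lemma~\ref{lem:frame}(ii).
Nakayama's lemma gives $(f_1,\ldots,f_m)\OO_{U,x}=J$. Thus $V(f_1,\ldots,f_m)$ coincides with
$\Sigma^\circ$ near $x$, which is condition (i).

A common zero of the $f_i$ on $\Lambda$ lies in $\pi^{-1}(q)$ for some $q\in T$. By the choice of
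$\varphi_m$, the point $q$ is one of the $q_j$. On $\pi^{-1}(q_j)$ we have
$\varphi_m/y_1^b=\beta_jw_j^2$ by \eqref{eq:last-value}, so the zero lies on $D_j$. Therefore
\[
        V(f_1,\ldots,f_m,y_0)=\ell\cup D_1\cup\cdots\cup D_d\subset\Sigma,
\]
which is condition (ii). Proposition~\ref{prop:criterion}, with the form $\gamma$ of
Proposition~\ref{prop:scroll}, now gives $m+1=n-1$ forms whose zero set is $C\cup\ell$.
\end{proof}

\begin{corollary}\label{cor:general-line}
Let $n\ge4$, and let $C\subset\PP^n$ be a smooth connected curve not contained in a plane. If
$\ell$ is a general line through a general point of $C$, then $C\cup\ell$ is a set-theoretic
complete intersection.
\end{corollary}

\begin{proof}
By the trisecant lemma \cite[Chapter~III, \S1]{ACGH}, a general chord of $C$ meets $C$ in only
two points. So projection from a general point of $C$ maps $C$ birationally onto a curve in
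$\PP^{n-1}$. Since $n-1\ge3$, projection from a general point of $\PP^{n-1}$ is birational on
that curve. The composite is projection from $\ell$, and Theorem~\ref{thm:curve} applies.
\end{proof}

\begin{remark}[The role of the intersection point]\label{rem:point}
The condition $C\cap\ell\ne\emptyset$ is necessary, by connectedness. In the proof it makes
$C^\circ$ affine, and it supplies the divisors $\kappa E$ and $Ne$ in
Proposition~\ref{prop:scroll} and Lemma~\ref{lem:frame}. No relation in $\Pic C$ among $H$,
$K_C$ and $E$ is assumed. The proof of Theorem~\ref{thm:curve} does not use the characteristic
of $k$.
\end{remark}

\section{From curves to higher dimension}\label{sec:higher}

\subsection{Adding a subvariety}

We first show that a hypersurface section can be enlarged to the whole variety without
increasing the number of equations.

\begin{proposition}\label{prop:adding}
Let $Y\subset\PP^n$ be an irreducible closed set with $\dim Y\le n-3$. Let $h$ be a form such
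that $Y^\circ=Y\setminus V(h)$ is nonempty. Assume that
\begin{equation}\label{eq:local-equations}
 Y^\circ\text{ is an open subset of }V(G_1,\ldots,G_{n-2})\text{ for some forms }G_i .
\end{equation}
If $Z$ is a closed set with $\ara(Z)\le n-1$ and $Z\cap Y=V(h)\cap Y$, then
$\ara(Z\cup Y)\le n-1$.
\end{proposition}

\begin{proof}
Write $Z=V(F_1,\ldots,F_{n-1})$ with forms of equal degree. They define a morphism
$Y^\circ\to\PP^{n-2}$, which is not surjective since $\dim Y\le n-3$. After a linear change of
the $F_i$, it misses $[0:\cdots:0:1]$. Then
\[
        Y\cap V(F_1,\ldots,F_{n-2})=Y\cap Z .
\]
So powers $F_{n-1}^\alpha$ and $h^{\alpha'}$ of the same degree lie in
$(F_1,\ldots,F_{n-2})+I(Y)$. It follows that there is a form $y$ that is congruent to
$F_{n-1}^\alpha$ modulo $(F_1,\ldots,F_{n-2})$ and to $h^{\alpha'}$ modulo $I(Y)$. Thus
\[
        Z=V(F_1,\ldots,F_{n-2},y),\qquad Y\cap V(y)=Y\cap Z .
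\]

Replace the $G_i$ by powers so that their degrees are divisible by $\deg h$. They lie in $I(Y)$.
By \eqref{eq:local-equations}, there is an integer $c$ such that
$I(Y)^c\subset(G_1,\ldots,G_{n-2})$ locally at every point of $Y^\circ$. The ideal
$I(Y)^{c+1}+(y)$ has zero set $Y\cap Z$, on which $h$ and the $F_i$ vanish. Take $N$ large and
divisible by $\deg h$, and define $N_i$ by requiring that $F_i^N$ and $h^{N_i}G_i$ have the same
degree. Both forms then lie in $I(Y)^{c+1}+(y)$. Hence there are forms $f_1,\ldots,f_{n-2}$ with
\[
        f_i\equiv F_i^N\pmod{(y)},\qquad f_i\equiv h^{N_i}G_i\pmod{I(Y)^{c+1}} .
\]
The first congruence gives $V(f_1,\ldots,f_{n-2},y)=Z$. By the second and Nakayama's lemma, the
$f_i$ and the $G_i$ generate the same ideal at every point of $Y^\circ$. So
$Y^\circ=Y\setminus Z$ is open in $V(f_1,\ldots,f_{n-2})$. Apply
Proposition~\ref{prop:criterion} with $\Sigma=Y$ and $\gamma=0$.
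\end{proof}

Condition \eqref{eq:local-equations} holds as soon as $h$ vanishes on a small degeneracy locus.

\begin{lemma}\label{lem:degeneracy}
Let $Y\subset\PP^n$ be a smooth connected projective variety of dimension $j$, with
$2\le j\le n-3$. Let $\ell_0\subset Y$ be a line or the empty set. There is a smooth closed subset
$\Delta\subset Y\setminus\ell_0$, closed in $Y$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dim\Delta\le1$, and $\Delta$ is finite if $j=2$;
\item condition \eqref{eq:local-equations} holds for every form $h$ that vanishes on $\Delta$
      but not on all of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cN_Y=\cI_Y/\cI_Y^2$, a vector bundle of rank $n-j$.

Suppose first that $j\ge3$. Choose $a>0$ with $\cI_Y(a)$ globally generated, and take general
sections $G_1,\ldots,G_{n-2}$ of this sheaf. Let $\Delta$ be the locus where
$\OO_Y^{n-2}\to\cN_Y(a)$ is not surjective. Among $(n-j)\times(n-2)$ matrices, those of corank
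one form a smooth locus of codimension $j-1$, and those of larger corank have codimension $2j$.
By generic smoothness, $\Delta$ is empty or a smooth curve. It misses $\ell_0$ because
$j-1\ge2$. The $G_i$ generate $\cI_Y$ at every point of $Y\setminus\Delta$, which gives (ii).

Suppose now that $j=2$. Here we use Ferrand's construction again. For $c\gg0$ put
$L=(\det\cN_Y)^{-1}(c)$. The bundle $\cN_Y^\vee\otimes L$ is globally generated of rank
$n-2\ge3$, so there is a surjection $\cN_Y\to L$. Let $\cJ$ be the kernel of $\cI_Y\to L$.
Locally $\cI_Y=(\xi_1,\ldots,\xi_{n-3},\eta)$ and $\cJ=(\xi_1,\ldots,\xi_{n-3},\eta^2)$. Thus
$\cF=\cJ/\cI_Y\cJ$ is an extension of $\ker(\cN_Y\to L)$ by $L^2$. It is a vector bundle on $Y$
of rank $n-2$ and determinant $\OO_Y(c)$.

Choose $a>0$ with $\cJ(a)$ globally generated, and take general sections $G_1,\ldots,G_{n-3}$ of
$\cJ(a)$. Their images in $\cF(a)$ are dependent only in codimension two, so along a finite set
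$\Delta$ that misses $\ell_0$. On $Y\setminus\Delta$, the cokernel of $\OO_Y(-a)^{n-3}\to\cF$ is
the line bundle $\OO(c+(n-3)a)$. Given $h$ as in (ii), choose $b>0$ so that $\deg h$ divides
$b+c+(n-3)a$. The twist of the cokernel by $\OO(b)$ is then generated on $Y^\circ$ by a power of
$h$. Lift this generator to a section of $\cJ(b)$ over the affine set $\{h\ne0\}$, and multiply
it by a power of $h$ to obtain a form $G_{n-2}$. By Nakayama's lemma, $G_1,\ldots,G_{n-2}$
generate $\cJ$ at every point of $Y^\circ$.
\end{proof}

\subsection{Surfaces containing a line}

We use the following version of Bertini's theorem \cite{AltmanKleiman}. Let $\Delta$ be a smooth
closed subset of a smooth connected projective variety $Y$, with $\dim Y\ge2$ and
$2\dim\Delta<\dim Y$, and let $\cL$ be a line bundle on $Y$. Then for $c\gg0$ a general divisor
in $|\cL(c)|$ containing $\Delta$ is smooth and connected.

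\begin{lemma}\label{lem:surface-line}
Let $n\ge4$, and let $Y\subset\PP^n$ be a smooth connected surface, other than a plane, that
contains a line $\ell$. For every finite set $\Delta\subset Y\setminus\ell$ there is a form $h$,
vanishing on $\Delta$ but not on all of $Y$, such that $\ara(Y\cap V(h))\le n-1$.
\end{lemma}

\begin{proof}
Projection from $\ell$ extends to a morphism $\bar\pi:Y\to\PP^{n-2}$, defined by sections of
$\OO_Y(1)(-\ell)$. It is nonconstant since $Y$ is not a plane.

Suppose that its image is a surface. Choose $x\in Y\setminus\ell$ such that the fiber of
$\bar\pi$ through $x$ is finite, reduced, and disjoint from $\Delta$. For $c\gg0$, a general
curve $C\in|\OO_Y(c)(-\ell)|$ through $\Delta\cup\{x\}$ is smooth and connected, and it avoids
the other points of this fiber. It meets $\ell$ because it is ample, and $C\cup\ell=Y\cap V(h)$
for a form $h$ of degree $c$. The finite morphism $\bar\pi|_C$ has a fiber consisting of one
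reduced point, so it is birational onto its image. Theorem~\ref{thm:curve} applies.

Suppose instead that the image is a curve. Choose a form $h$ on $\PP^{n-2}$ that vanishes on
$\bar\pi(\Delta)$ and meets this curve in a finite set $T$. Regard $h$ as a form on $\PP^n$
vanishing on $\ell$, and put $Z=Y\cap V(h)$. Then $Z$ lies in the union of the planes
$\Pi_q\supset\ell$ over the points $q\in T$. Since $Z$ has pure dimension one and these planes
meet only along $\ell$, each $Z\cap\Pi_q$ is a plane curve containing $\ell$. By repeated use of
Lemma~\ref{lem:glue}, a single form cuts out $Z$ on $\bigcup_q\Pi_q$. The nonempty set
$T\subset\PP^{n-2}$ is the zero set of $n-2$ forms \cite{EisenbudEvans}, and in $\PP^n$ these
forms define $\bigcup_q\Pi_q$. Hence $\ara(Z)\le n-1$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:intro-line} and~\ref{thm:intro-residual}]
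Both statements are clear when $X$ is a linear space, so we exclude this case. If $X$ is a plane
curve, its union with a line in the same plane is a complete intersection. All other curves are
covered by Corollary~\ref{cor:general-line}. We may thus assume that $r=\dim X\ge2$.

For Theorem~\ref{thm:intro-line} let $\ell_0$ be a line on $X$, and for
Theorem~\ref{thm:intro-residual} let $\ell_0=\emptyset$. We construct smooth connected varieties
\[
        X=X_r\supset X_{r-1}\supset\cdots\supset X_2\supset\ell_0,\qquad \dim X_j=j .
\]
Given $X_j$, let $\Delta_j$ be as in Lemma~\ref{lem:degeneracy}. If $j\ge3$, then
$\Delta_j\sqcup\ell_0$ is smooth of dimension at most one. By Bertini's theorem it lies in a
smooth connected hypersurface section $X_{j-1}=X_j\cap V(h_j)$. The pair $(X_j,h_j)$ satisfies
\eqref{eq:local-equations}. The surface $X_2$ is not a plane, since $\deg X_2\ge\deg X\ge2$, and
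the set $\Delta_2$ is finite.

In the situation of Theorem~\ref{thm:intro-line}, Lemma~\ref{lem:surface-line} gives a form
$h_2$ vanishing on $\Delta_2$ such that the curve $X_1=X_2\cap V(h_2)$ has $\ara(X_1)\le n-1$.
Apply Proposition~\ref{prop:adding} with $Y=X_j$, $h=h_j$ and $Z=X_{j-1}$, successively for
$j=2,\ldots,r$. This gives $\ara(X)\le n-1$.

In the situation of Theorem~\ref{thm:intro-residual}, choose a smooth connected hypersurface
section $X_1=X_2\cap V(h_2)$ through $\Delta_2$, with $\deg h_2\ge2$. For degree reasons every
hyperplane containing $X_1$ contains $X_2$, so $X_1$ is not a plane curve. Let $\ell$ be a
general line through a general point $o$ of $X_1$. By Corollary~\ref{cor:general-line},
$\ara(X_1\cup\ell)\le n-1$. The cone over $X$ with vertex $o$ is a proper subset of $\PP^n$, so
$\ell\cap X=\{o\}$. Hence $(X_{j-1}\cup\ell)\cap X_j=X_{j-1}$ for $j\ge2$. Apply
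Proposition~\ref{prop:adding} with $Y=X_j$, $h=h_j$ and $Z=X_{j-1}\cup\ell$, successively for
$j=2,\ldots,r$. This gives $\ara(X\cup\ell)\le n-1$.
\end{proof}

\section{Sharpness, earlier results, and scope}\label{sec:scope}

The lower bound needed for Corollary~\ref{cor:intro-exact} is well known; compare
\cite{BadescuValla} and \cite[Proposition~2.17]{Varbaro}. We recall the argument.

\begin{lemma}\label{lem:lower}
If $X\subset\PP^n$ is closed and $\ara(X)\le n-2$, then $H^1_{\mathrm{\acute et}}(X,\ZZ/l)=0$ for
every prime $l$.
\end{lemma}

\begin{proof}
The complement $\PP^n\setminus X$ is covered by $n-2$ affine open sets. Artin's vanishing theorem
and the Mayer--Vietoris sequence show that its \'etale cohomology with coefficients in $\ZZ/l$
vanishes above degree $2n-3$. By Poincar\'e duality, $H^2_c(\PP^n\setminus X,\ZZ/l)=0$; see
\cite[Chapter~VI]{Milne} for both theorems. Hence $H^1_{\mathrm{\acute et}}(X,\ZZ/l)$ is a
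quotient of $H^1_{\mathrm{\acute et}}(\PP^n,\ZZ/l)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro-exact}]
The first assertion follows from Theorem~\ref{thm:intro-line} and Lemma~\ref{lem:lower}. A scroll
of dimension at least two is a projective bundle over a curve, embedded with linear fibers. It
contains lines, and its first cohomology is that of the base. Finally, let $C\subset\PP^N$ have
positive genus, so that $N\ge2$. The Segre product $C\times\PP^r$ is a scroll of codimension
$N(r+1)-1\ge3$.
\end{proof}

Singh and Walther showed that the Segre product of a smooth plane cubic with $\PP^1$ has
arithmetic rank four in $\PP^5$ \cite{SinghWalther}. This is the smallest Segre product in
Corollary~\ref{cor:intro-exact}. Varbaro studied further Segre products, including lower bounds
when one factor is a curve of positive genus \cite{Varbaro}. For rational normal scrolls,
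B\u adescu and Valla proved that the arithmetic rank is $n-2$ \cite{BadescuValla}. The hypothesis
on the genus in the corollary therefore cannot be omitted.

More is known for curves in positive characteristic, where Frobenius is available. There every
affine curve is a set-theoretic complete intersection \cite{CowsikNori}, and so are certain
projective curves, among them the monomial rational quartic in $\PP^3$
\cite{HartshorneCharP}. In characteristic zero, Djaljapayan has recently proved that two
equations defining a smooth rational quartic would both have degree at least five
\cite{Djaljapayan}.

Our results concern smooth varieties of codimension at least three. They say nothing about two
equations in $\PP^3$. For $n=3$, hypothesis \eqref{eq:hypothesis} would force $C$ to be rational.
In higher dimension, the codimension is used in Proposition~\ref{prop:adding}, to find a point
outside the image of $Y^\circ$, and in the surface case of Lemma~\ref{lem:degeneracy}.

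\section{Concluding remarks}

For smooth connected varieties of codimension at least three, question \eqref{eq:problem} has a
positive answer up to one line, and a positive answer outright when the variety contains a line.
The passage to higher dimension needs only the addition step of Section~\ref{sec:higher}. The
same argument shows that if all smooth connected curves in $\PP^n$ were set-theoretic complete
intersections, then \eqref{eq:problem} would hold for all smooth subvarieties of $\PP^n$ of
codimension at least three.

The main remaining question is whether the line can be removed from $C\cup\ell$. Our construction
cannot do this as it stands, because the last equation vanishes on the whole residual surface
$\Sigma'$ exactly along $\ell$. Other questions seem more accessible. Does
Theorem~\ref{thm:curve} hold for every line meeting $C$, and for singular curves? Does
Theorem~\ref{thm:intro-line} hold in codimension two? How small can the degrees of the equations
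be, in terms of the degree and genus of $C$?

\end{document}
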